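\documentclass[12pt,leqno]{amsart}
\usepackage{amsmath,amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\e}{\varepsilon}
\newcommand{\calM}{\mathcal M}
\newcommand{\calN}{\mathcal N}
\newcommand{\calF}{\mathcal F}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[Maximal inequalities for sections]{Sharp maximal inequalities for the sections of an arbitrary convex function}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove maximal inequalities for the sections of any convex function on any convex domain in $\R^n$, $n\ge2$. No equation, doubling condition or boundary regularity is assumed. The maximal operator over all sections is bounded on $L^p$ for $p>n$, and the maximal operator over sections of comparable heights is bounded on $L^p$ for $p>2n/(n+1)$. The constants depend only on $n$ and $p$. Both ranges are optimal, even among smooth solutions of $\det D^2\phi=1$ in a ball. As applications we obtain covering theorems and a sharp differentiation theorem for sections.
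\end{abstract}
\maketitle

\section{Introduction}

Much of the regularity theory for the Monge--Amp\`ere equation and its linearization rests on real analysis in which balls are replaced by sections, the sets where the convex solution lies below an affine function. Covering lemmas and maximal functions for sections enter Caffarelli's $W^{2,p}$ estimates \cite{C1}, the Harnack inequality of Caffarelli--Guti\'errez \cite{CG2}, the $W^{2,1}$ theorem of De Philippis--Figalli \cite{DF}, and the second derivative estimates for the linearized equation in \cite{GN,LN2}.

This real analysis was founded by Caffarelli--Guti\'errez \cite{CG1} for convex functions whose Monge--Amp\`ere measure is doubling. The sections then have the engulfing property, by Guti\'errez--Huang \cite{GH}, and they generate a space of homogeneous type, by Aimar--Forzani--Toledano \cite{AFT}. Using Savin's localization theorem \cite{S}, Le--Nguyen \cite{LN1} carried the theory up to the boundary. They assume that $\lambda\le\det D^2\phi\le\Lambda$, that the domain satisfies an interior ball condition, and that $\phi$ separates quadratically from its tangent planes on the boundary. Under these conditions they show that the maximal function is of weak type $(1,1)$ and bounded on $L^p$ for $p>1$. In all these works the sections have the engulfing property, and this is a real restriction: Forzani--Maldonado \cite{FM} showed that for entire strictly convex functions it is equivalent to doubling.

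The sections of a general convex function can be arbitrarily thin, their directions change with position and height, and two of them can meet without being comparable in any way. Such families of convex sets need not satisfy any maximal inequality, as the family of all rectangles shows. The positive results for convex bases in \cite{HS} concern families that are invariant under translations and dilations, which sections are not.

In this paper we show that convexity alone implies maximal inequalities with respect to Lebesgue measure, and we find their exact range. There are two critical exponents: $n$ when all heights are allowed, and $2n/(n+1)$ when the height is fixed. The results apply to solutions of the Monge--Amp\`ere equation with any right hand side and any boundary data, and to Brenier potentials with any target measure. They also determine when the $L^p$ estimate of \cite{LN1} is uniform: its constant can be taken independent of the domain, the boundary data and $\lambda,\Lambda$ if and only if $p>n$. We are not aware of an earlier maximal inequality for the sections of a general convex function.

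The exponent $n$ comes from splitting a section into symmetric sections. These are the analogue for functions of the Macbeath regions of a convex body \cite{M,ELR}, and are related to Caffarelli's centered sections \cite{C2}. The exponent $2n/(n+1)$ lies deeper. We compare a section of $\phi$ with a section of its Legendre transform one coordinate at a time, in the spirit of Knothe \cite{K}, taking the coordinates in opposite orders on the two sides. This produces explicit weights for a Schur test. To verify the test we prove a weighted version of the B\'ar\'any--Larman estimate \cite{BL} for the wet part of a convex body. A correspondence between the caps of a body and of its polar was used in \cite{AAFM} to count Macbeath regions.

Section~\ref{sec:main} contains the precise statements. Section~\ref{sec:tools} collects elementary facts on symmetric and dual sections, and Section~\ref{sec:wet} proves the weighted estimate. The maximal inequalities and their applications are proved in Section~\ref{sec:max}. The examples are in Section~\ref{sec:sharp}.

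\section{Statement of the main results}\label{sec:main}

Throughout, $n\ge2$ unless stated otherwise, $\Omega\subset\R^n$ is a nonempty open convex set, and $\phi:\Omega\to\R$ is convex. A \emph{section} of $\phi$ is a nonempty bounded set
\[
S=\{x\in\Omega:\ \phi(x)<L(x)\},\qquad L\ \text{affine},
\]
and its \emph{height} is $\sup_\Omega(L-\phi)$. Sections may reach $\partial\Omega$. If $\phi$ is differentiable at $y$, the set obtained from $L(x)=\phi(y)+\nabla\phi(y)\cdot(x-y)+t$ is denoted by $S_\phi(y,t)$. We write $\av{f}{E}=|E|^{-1}\int_Ef\,dx$ and define, for $y\in\Omega$,
\begin{align*}
\calM_\phi f(y)&:=\sup\{\av{|f|}{S}:\ S\ni y\ \text{a section}\},\\
\calM_{\phi,t}f(y)&:=\sup\{\av{|f|}{S}:\ S\ni y\ \text{a section with height in }[t,2t]\},
\end{align*}
with $\sup\emptyset=0$. The operator $\calM_\phi$ dominates the centered maximal function of \cite{LN1}.

The letters $c,C$ stand for positive constants that depend only on the dimension and on the exponents in the statement at hand. They never depend on $\phi$, $\Omega$ or $t$.

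Our first theorem concerns sections of all heights.

\begin{theorem}\label{thm:all}
Let $\phi$ be any convex function on $\Omega$.
\begin{itemize}
\item[(i)] For every measurable $E\subset\Omega$ and every $\beta>0$,
\[
|\{\calM_\phi\chi_E>\beta\}|\le C\beta^{-n}|E|.
\]
Consequently $\calM_\phi$ maps the Lorentz space $L^{n,1}(\Omega)$ into $L^{n,\infty}(\Omega)$.
\item[(ii)] If $p>n$, then $\|\calM_\phi f\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}$.
\end{itemize}
\end{theorem}

For sections of comparable heights the range is larger, and it contains $p=2$ in every dimension.

\begin{theorem}\label{thm:one}
Let $\phi$ be any convex function on $\Omega$ and let $t>0$. If $p>\frac{2n}{n+1}$, then
\[
\|\calM_{\phi,t}f\|_{L^p(\Omega)}\le C\|f\|_{L^p(\Omega)}.
\]
\end{theorem}

For $\phi=0$ on a bounded domain, this bounds the maximal function over all caps of an arbitrary convex body.

The geometric input for Theorem~\ref{thm:one} is the following proposition. Let $K\subset\R^n$ be a bounded open convex set. For $x\in K$ let
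\[
M_K(x):=(K-x)\cap(x-K),\qquad v_K(x):=|M_K(x)|,
\]
so that $x+M_K(x)$ is the Macbeath region at $x$. For $1\le k\le n$ put
\begin{gather*}
a_k^\pm(x):=\sup\{\pm(x_k'-x_k):\ x'\in K,\ x'_j=x_j\text{ for all }j>k\},\\
d_k:=\min\{a_k^+,a_k^-\},\qquad \ell_k:=a_k^++a_k^-,\qquad
W_K:=\prod_{k=1}^n d_k^{-\frac{k-1}{n+1}}\,\ell_k^{-\frac{n-k}{n+1}}.
\end{gather*}

\begin{proposition}\label{prop:wet}
If $n\ge1$ and $0<s<\frac2{n+1}$, then
\begin{align}
\int_K v_K^{-s}\,W_K\,dx&\le C|K|^{\frac{2}{n+1}-s},\label{weighted}\\
\int_K v_K^{-s}\,dx&\le C|K|^{1-s}.\label{unweighted}
\end{align}
\end{proposition}

Estimate \eqref{unweighted} follows from the work of B\'ar\'any--Larman \cite{BL}, and it is also a consequence of \eqref{weighted}. The new point is the weight $W_K$.

Theorems~\ref{thm:all} and~\ref{thm:one} yield a covering lemma with controlled overlap and a covering theorem of Krylov--Safonov type.

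\begin{corollary}\label{cor:cover}
Let $\calF$ be a family of sections of a convex function, and let $U$ be their union.
\begin{itemize}
\item[(i)] If $\calF$ is finite, it has a subfamily $S_1,\dots,S_m$ such that
\[
|U|\le C\Big|\bigcup_kS_k\Big|,\qquad
\int\Big(\sum_k\chi_{S_k}\Big)^q dx\le C\Big|\bigcup_kS_k\Big|
\quad\text{for }1\le q<\frac n{n-1}.
\]
If all heights lie in an interval $[t,2t]$, this holds for $1\le q<\frac{2n}{n-1}$.
\item[(ii)] Let $E\subset U$ be measurable and $0<\delta<1$. If $|E\cap S|\le\delta|S|$ for all $S\in\calF$, then $|E|\le\big(1-c(1-\delta)^n\big)|U|$.
\end{itemize}
\end{corollary}

We also obtain a differentiation theorem.

\begin{corollary}\label{cor:diff}
If $\phi$ is strictly convex and $f\in L^{n,1}_{\rm loc}(\Omega)$, then
\[
\lim_{t\to0}\av{|f-f(y)|}{S_\phi(y,t)}=0\qquad\text{for a.e. }y\in\Omega.
\]
\end{corollary}

Finally, the exponents in Theorems~\ref{thm:all} and~\ref{thm:one} and in Corollary~\ref{cor:diff} cannot be improved.

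\begin{theorem}\label{thm:sharp}
Let $\Omega$ be the ball $B_1(e_n)$.
\begin{itemize}
\item[(i)] There are a strictly convex $\phi\in C(\overline\Omega)$ and $0\le f\in L^n(\Omega)$ such that $\limsup_{t\to0}\av{f}{S_\phi(y,t)}=\infty$ for all $y$ in a set of positive measure.
\item[(ii)] For $\phi(x)=|x|$ there is $0\le f\in L^{2n/(n+1)}(\Omega)$ such that $\lim_{t\to0}\av{f}{S_\phi(y,t)}=\infty$ for all $y\in\Omega$.
\item[(iii)] Let $\phi$ range over the convex functions in $C^\infty(\overline\Omega)$ with $\det D^2\phi=1$. The weak type $(p,p)$ norms of $\calM_\phi$ are unbounded if $1\le p\le n$. Those of $\calM_{\phi,t}$, $t>0$, are unbounded if $1\le p\le\frac{2n}{n+1}$. Both statements remain true if only the sections $S_\phi(y,t)$ are used at the point $y$.
\end{itemize}
\end{theorem}

Lebesgue measure is comparable to the Monge--Amp\`ere measure in the setting of \cite{LN1}, but in general it cannot be replaced by it; see Remark~\ref{rem:MA}. We do not know whether Theorem~\ref{thm:one} has an endpoint version like Theorem~\ref{thm:all}(i).

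\section{Symmetric sections and the Legendre transform}\label{sec:tools}

A section contained in a ball $B$ is also a section, with the same height, of the restriction of $\phi$ to $\Omega\cap B$. By monotone convergence it suffices to prove Theorems~\ref{thm:all} and~\ref{thm:one} for bounded $\Omega$, and we assume that $\Omega$ is bounded until those proofs are complete. Then the Legendre transform $\phi^*(\xi)=\sup_{x\in\Omega}(x\cdot\xi-\phi(x))$ is finite on $\R^n$.

We use two classical facts about a bounded open convex set $K$. If $z$ is its centroid, then $z-K\subset n(K-z)$. If $K=-K$, then a linear image of $K$ lies between $B_1$ and $B_{\sqrt n}$ (John's lemma). Writing $^\circ$ for the polar set, these give
\begin{equation}\label{mahler}
c\le|K|\,|(K-K)^\circ|\le C.
\end{equation}

\subsection{Symmetric sections}
Let $u$ be convex on an open convex set $V$, and equal to $+\infty$ outside $V$. For $x\in V$ and $t>0$ define
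\[
Q_u(x,t):=\{a:\ u(x+a)+u(x-a)-2u(x)<t\},\qquad R_u(x,t):=x+\tfrac14Q_u(x,t).
\]
The set $Q_u(x,t)$ is open, convex and symmetric. It increases with $t$, and $Q_u(x,\lambda t)\subset\lambda Q_u(x,t)$ for $\lambda\ge1$. We use three choices of $u$: the function $\phi$, the function $\phi^*$, and the zero function on a bounded open convex set $K$, for which $Q_u(x,t)=M_K(x)$. In each case $Q_u(x,t)$ is bounded; for $\phi^*$ this is shown in the proof of Lemma~\ref{lem:dual}.

The next lemma is the counterpart of a lemma of Ewald--Larman--Rogers \cite{ELR}.

\begin{lemma}\label{lem:stable}
If $y\in R_u(x,t)$, then $\frac14Q_u(x,t)\subset Q_u(y,t)\subset2Q_u(x,t)$.
\end{lemma}

\begin{proof}
After a translation and the subtraction of a supporting affine function, we may assume $x=0$ and $u\ge u(0)=0$. Let $Q=Q_u(0,t)$. By convexity, $u<t/2$ on $\frac12Q$ and $u(y)+u(-y)<t/4$. If $a\in\frac14Q$, then $y\pm a\in\frac12Q$, and so $a\in Q_u(y,t)$. If $a\in Q_u(y,t)$, then
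\[
u(\tfrac a2)+u(-\tfrac a2)\le\tfrac12\big(u(y+a)+u(y-a)\big)+u(-y)<\tfrac t2+u(y)+u(-y)<t,
\]
and so $a\in2Q$.
\end{proof}

\begin{lemma}\label{lem:average}
Let $E,E'\subset V$ be measurable, with $R_u(x,t)\subset E'$ for all $x\in E$. Then for every measurable $g\ge0$,
\[
\int_Eg\,dx\le8^n\int_{E'}\av{g}{R_u(y,t)}\,dy.
\]
\end{lemma}

\begin{proof}
Let $x\in E$ and $y\in x+\frac1{16}Q_u(x,t)$. Then $y\in E'$. By Lemma~\ref{lem:stable}, $x\in R_u(y,t)$ and $|R_u(y,t)|\le2^{-n}|Q_u(x,t)|$. Hence $\int_{E'}\chi_{R_u(y,t)}(x)|R_u(y,t)|^{-1}dy\ge8^{-n}$. Multiply by $g(x)$ and integrate over $E$.
\end{proof}

\subsection{Sections and dual sections}
For $x\in\Omega$ and $\xi\in\R^n$ put
\begin{gather*}
D(x,\xi):=\phi(x)+\phi^*(\xi)-x\cdot\xi\ge0,\\
S(\xi,t):=\{x\in\Omega:D(x,\xi)<t\},\qquad S^*(x,t):=\{\xi\in\R^n:D(x,\xi)<t\}.
\end{gather*}
The sets $S(\xi,t)$ are exactly the sections of $\phi$ of height $t$. The sets $S^*(x,t)$ are open and convex, and they are bounded because $x$ is an interior point of $\Omega$. The definition of $D$ gives the identity
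\begin{equation}\label{four}
(x'-x)\cdot(\xi'-\xi)=D(x',\xi)+D(x,\xi')-D(x,\xi)-D(x',\xi').
\end{equation}
In each variable separately, $D$ is convex with infimum $0$. Dilating about a near minimum point, we get for $\lambda\ge1$
\begin{equation}\label{dilate}
|S(\xi,\lambda t)|\le\lambda^n|S(\xi,t)|,\qquad|S^*(x,\lambda t)|\le\lambda^n|S^*(x,t)|.
\end{equation}
The second differences of $D$ in $x$ are those of $\phi$, and its second differences in $\xi$ are those of $\phi^*$. Since $D\ge0$, it follows that whenever $D(x,\xi)<t$,
\begin{align}
M_{S(\xi,t)}(x)&\subset Q_\phi(x,2t),& x+Q_\phi(x,t)&\subset S(\xi,3t),\label{incl}\\
M_{S^*(x,t)}(\xi)&\subset Q_{\phi^*}(\xi,2t),& \xi+Q_{\phi^*}(\xi,t)&\subset S^*(x,3t).\label{incl*}
\end{align}
We abbreviate
\[
v(x):=|Q_\phi(x,1)|,\qquad w(\xi):=|Q_{\phi^*}(\xi,1)|.
\]

\begin{lemma}\label{lem:dual}
For all $\xi\in\R^n$ and $x\in\Omega$,
\[
c\le w(\xi)\,|S(\xi,1)|\le C,\qquad v(x)\,|S^*(x,1)|\le C.
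\]
\end{lemma}

\begin{proof}
Let $S=S(\xi,1)$. If $\eta\in Q_{\phi^*}(\xi,1)$ and $x,x'\in S$, then $D(x,\xi+\eta)<3$ by \eqref{incl*}, and so $(x'-x)\cdot\eta<4$ by \eqref{four}. Thus $Q_{\phi^*}(\xi,1)\subset4(S-S)^\circ$. In the same way, \eqref{incl} gives $Q_\phi(x,1)\subset4(S^*-S^*)^\circ$ with $S^*=S^*(x,1)$. Both upper bounds now follow from \eqref{mahler}.

For the lower bound, let $\eta\in\frac14(S-S)^\circ$ and fix $z\in\Omega$ with $D(z,\xi)<\frac12$. If $x\in\Omega$ and $h=D(x,\xi)$, then $z+\frac{x-z}{1+2h}\in S$ by convexity. Therefore $\pm\eta\cdot(x-z)-h\le\frac{1+2h}4-h\le\frac14$. Taking the supremum in $x$ gives
\[
\phi^*(\xi\pm\eta)-\phi^*(\xi)\mp\eta\cdot z\le\tfrac14.
\]
Adding the two inequalities shows that $\eta\in Q_{\phi^*}(\xi,1)$, and we apply \eqref{mahler} again.
\end{proof}

\section{A weighted estimate for Macbeath regions}\label{sec:wet}

Here we prove Proposition~\ref{prop:wet} by removing one variable at a time. We start with a form of the approximation theorem of Dudley \cite{D} and Bronshtein--Ivanov \cite{BI}.

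\begin{lemma}\label{lem:dudley}
Let $M\subset\R^N$ be bounded, open, convex and symmetric, let $u:M\to[0,2]$ be convex, and let $0<\delta\le1$. There are at most $C\delta^{-N/2}$ affine functions $L_i\le u$ such that $u\le\max_iL_i+\delta$ on $\frac14M$.
\end{lemma}

\begin{proof}
We may assume $B_1\subset M\subset B_{\sqrt N}$. The points $y+q$ with $y\in\frac14M$ and $q\in\partial u(y)$ then lie in $B_C$. Choose a maximal $\sqrt\delta$-separated set $\{y_i+q_i\}$ of such points. It has at most $C\delta^{-N/2}$ elements. Put $L_i(y)=u(y_i)+q_i\cdot(y-y_i)$. Given $y$ and $q$ as above, there is $i$ such that
\[
u(y)-L_i(y)\le(q-q_i)\cdot(y-y_i)\le\tfrac14|y+q-y_i-q_i|^2\le\delta.\qedhere
\]
\end{proof}

Write a bounded open convex set $K\subset\R\times\R^N$ as
\[
K=\{(z,y):\ y\in K',\ \alpha(y)<z<\alpha(y)+\ell(y)\},
\]
where $K'$ is the projection of $K$. The function $\alpha$ is convex, and $\alpha+\ell$ and $\ell$ are concave.

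\begin{lemma}\label{lem:fiber}
Let $N\ge1$ and $0<s<1$, and assume that \eqref{unweighted} holds in dimension $N$ for this $s$. Let $\omega=\prod_j\psi_j^{\,\gamma_j}$ be a finite product of real powers of positive concave functions on $K'$. Then for $0<\tau\le\frac12$,
\[
\int_{K'}\Big(\frac{\ell(y)}{v_K(\alpha(y)+\tau\ell(y),y)}\Big)^s\omega(y)\,dy
\le C\tau^{-\frac{s(N+2)}2}\int_{K'}v_{K'}^{-s}\,\omega\,dy,
\]
where $C$ depends only on $N$, $s$ and $\sum_j|\gamma_j|$.
\end{lemma}

\begin{proof}
Denote the integrand on the left by $g\omega$. Fix $y_0\in K'$ and put $M=M_{K'}(y_0)$, $R=y_0+\frac14M$ and $\ell_0=\ell(y_0)$. A positive concave function $\psi$ on $K'$ satisfies
\begin{equation}\label{slow}
\tfrac34\psi(y_0)\le\psi\le\tfrac54\psi(y_0)\quad\text{on }R.
\end{equation}
In particular $\omega\le C\omega(y_0)$ on $R$. By Lemma~\ref{lem:average} for the zero function on $K'$, it is enough to prove
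\begin{equation}\label{local}
\av{g}{R}\le C\tau^{-s(N+2)/2}|R|^{-s}.
\end{equation}

For $a\in M$, the concavity of $\alpha+\ell$ gives $\alpha(y_0+a)+\alpha(y_0-a)-2\alpha(y_0)\le2\ell_0$. So $\alpha$ minus a supporting affine function at $y_0$ takes values in $[0,2\ell_0]$ on $y_0+M$. Lemma~\ref{lem:dudley} provides $m\le C\tau^{-N/2}$ distinct affine functions $L_i\le\alpha$ with $\alpha\le\max_iL_i+\tau\ell_0/16$ on $R$. Let $P_i$ be the set of points of $R$ where $L_i$ is strictly larger than all the others. These sets are open, convex and disjoint, and they cover $R$ up to a null set.

Let $y\in P_i$ and $x=(\alpha(y)+\tau\ell(y),y)$. For $a\in M_{P_i}(y)$ we have
\[
|\alpha(y\pm a)-\alpha(y)\mp\nabla L_i\cdot a|\le\tau\ell_0/16.
\]
If also $|z|<\tau\ell_0/16$, then the heights of the two points $x\pm(\nabla L_i\cdot a+z,\,a)$ above the graph of $\alpha$ differ from $\tau\ell(y)$ by less than $\tau\ell_0/8$. By \eqref{slow}, these heights are positive and less than $\frac{11}{16}\ell_0<\ell(y\pm a)$. Both points therefore belong to $K$, which shows that
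\[
v_K(x)\ge\tfrac18\tau\ell_0\,v_{P_i}(y).
\]
By \eqref{unweighted} for the sets $P_i$ and H\"older's inequality,
\[
\int_Rg\,dy\le C\tau^{-s}\sum_i\int_{P_i}v_{P_i}^{-s}\,dy\le C\tau^{-s}\sum_i|P_i|^{1-s}\le C\tau^{-s}m^s|R|^{1-s}.
\]
This is \eqref{local}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:wet}]
Put $\theta=\frac1{n+1}$ and $\e=2\theta-s>0$. Let $K_k$ be the projection of $K$ onto the variables $(x_k,\dots,x_n)$. Then $a_k^\pm$ are the distances from $x_k$ to the endpoints of the fiber of $K_k$ over $(x_{k+1},\dots,x_n)$. So $d_k$ is positive and concave on $K_k$, and $\ell_k$ is positive and concave on $K_{k+1}$, with $\ell_n=|K_n|$. Comparing $\ell_k$ with a cone gives $|K_k|\ge\ell_k|K_{k+1}|/(n-k+1)$ for $k<n$. Hence
\begin{equation}\label{prod}
\ell_1\cdots\ell_n\le n!\,|K|\quad\text{on }K.
\end{equation}
Since $d_k\le\ell_k$, we get $W_K\ge c|K|^{-(n-1)\theta}$. Thus \eqref{weighted} implies \eqref{unweighted}.

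We prove \eqref{weighted} by induction on $n$. For $1\le N<n$ we have $s<\frac2{N+1}$, so we may use \eqref{unweighted} in dimension $N$ with our exponent $s$. Define
\[
\omega_k:=\prod_{j=k}^nd_j^{-(j-1)\theta}\ell_j^{-(n-j)\theta-\e},\qquad I_k:=\int_{K_k}v_{K_k}^{-s}\,\omega_k.
\]
By \eqref{prod}, it suffices to show $I_1\le C$. On the interval $K_n$ we have $v_{K_n}=2d_n$, and $s+(n-1)\theta=1-\e$. Therefore
\[
I_n=2^{-s}\ell_n^{-\e}\int_{K_n}d_n^{\,\e-1}\,dx_n\le C.
\]
This settles the case $n=1$.

Now let $k<n$, and write $K_k$ as in Lemma~\ref{lem:fiber}, with $K'=K_{k+1}$, $N=n-k$ and $\ell=\ell_k$. On the lower half of each fiber substitute $x_k=\alpha+\tau\ell$, so that $d_k=\tau\ell$ and $dx_k=\ell\,d\tau$. The resulting power of $\ell$ is $1-(n-1)\theta-\e=s$. By Lemma~\ref{lem:fiber}, the lower halves contribute to $I_k$ the amount
\[
\int_0^{1/2}\tau^{-(k-1)\theta}\int_{K_{k+1}}\Big(\frac{\ell}{v_{K_k}(\alpha+\tau\ell,y)}\Big)^s\omega_{k+1}\,dy\,d\tau
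\le CI_{k+1}\int_0^{1/2}\tau^{-\kappa}d\tau,
\]
where
\[
\kappa=(k-1)\theta+\frac{s(n-k+2)}2=1-\frac{\e(n-k+2)}2<1.
\]
The upper halves are treated by reflecting $x_k$. Hence $I_k\le CI_{k+1}$, and so $I_1\le C$.
\end{proof}

\section{Maximal function estimates and covering theorems}\label{sec:max}

\subsection{Sections of all heights}
In this subsection $Q=Q_\phi$ and $R=R_\phi$. For $\lambda\ge1$ define
\[
\calN_\lambda f(y):=\sup\{\av{|f|}{R(x,t)}:\ x\in\Omega,\ t>0,\ y\in x+\lambda Q(x,t)\}.
\]

\begin{lemma}\label{lem:vitali}
For $\beta>0$ and $1<p<\infty$,
\[
|\{\calN_\lambda f>\beta\}|\le(44\lambda)^n\beta^{-1}\|f\|_{L^1},\qquad
\|\calN_\lambda f\|_{L^p}\le C\lambda^{n/p}\|f\|_{L^p}.
\]
\end{lemma}

\begin{proof}
Suppose that $z\in R(x,t)\cap R(x',t')$ and $t'\le t$. By Lemma~\ref{lem:stable},
\[
Q(x',t')\subset4Q(z,t')\subset4Q(z,t)\subset8Q(x,t).
\]
Hence $x'-x\in\frac94Q(x,t)$ and $x'+\lambda Q(x',t')\subset x+11\lambda Q(x,t)$.

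Cover a compact subset of $\{\calN_\lambda f>\beta\}$ by finitely many sets $x_i+\lambda Q(x_i,t_i)$ with $\av{|f|}{R(x_i,t_i)}>\beta$. Go through the indices in order of decreasing $t_i$, and keep $i$ if $R(x_i,t_i)$ is disjoint from the sets already kept. The sets $x_i+11\lambda Q(x_i,t_i)$ with $i$ kept cover the compact set, and they have measure $(44\lambda)^n|R(x_i,t_i)|$. This proves the first estimate. The second follows by Marcinkiewicz interpolation with $\|\calN_\lambda f\|_{L^\infty}\le\|f\|_{L^\infty}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:all}]
We first show that
\begin{equation}\label{pointwise}
\calM_\phi f\le C_1\sum_{j\ge1}2^{-j}\calN_{12n2^j}f
\end{equation}
with a dimensional constant $C_1\ge1$. Let $y\in S=S(\xi,t)$ and $K=S(\xi,3t)$. By \eqref{dilate}, \eqref{incl} and Lemma~\ref{lem:average},
\begin{equation}\label{spread}
\av{|f|}{S}\le\frac C{|K|}\int_K\av{|f|}{R(x,t)}\,dx.
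\end{equation}
Translate so that the centroid of $K$ is $0$, and put $Z=K\cap(-K)$. Then $K-K\subset2nZ$. If $x\in(1-2^{-j})K$, then by \eqref{incl}
\[
2^{-j}Z\subset M_K(x)\subset Q(x,6t)\subset6Q(x,t).
\]
So $y-x\in12n2^jQ(x,t)$, and $\av{|f|}{R(x,t)}\le\calN_{12n2^j}f(y)$. The set $(1-2^{-j})K\setminus(1-2^{1-j})K$ has measure at most $n2^{-j}|K|$. Summing over these sets in \eqref{spread} gives \eqref{pointwise}.

By Lemma~\ref{lem:vitali}, the $j$th term of \eqref{pointwise} has $L^p$ norm at most $C2^{-j(1-n/p)}\|f\|_{L^p}$. This proves (ii).

For (i) we use Bourgain's summation argument \cite{B}. We may assume $\beta<1$. Put $g_j=\calN_{12n2^j}\chi_E\le1$, and let $J$ be the least integer with $C_12^{-J}\le\beta/2$. At a point where $\calM_\phi\chi_E>\beta$, \eqref{pointwise} gives $\sum_{j\le J}2^{J-j}g_j>1$. Since $\sum_{i\ge0}2^{-i/2}<4$, we have $g_j>\frac142^{-3(J-j)/2}$ there for some $j\le J$. As $n\ge2$, Lemma~\ref{lem:vitali} yields
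\[
|\{\calM_\phi\chi_E>\beta\}|\le C\sum_{j\le J}2^{jn}2^{3(J-j)/2}|E|\le C2^{Jn}|E|\le C\beta^{-n}|E|.
\]
The bound on $L^{n,1}$ follows from $|f|\le\sum_{k\in\mathbb Z}2^{k+1}\chi_{\{|f|>2^k\}}$, because $L^{n,\infty}$ has an equivalent norm.
\end{proof}

\subsection{Sections of comparable heights}
We deduce Theorem~\ref{thm:one} from an inequality in the space of slopes. For $f\ge0$ put
\[
Af(\xi):=\int_{S(\xi,3)}f\,dx.
\]

\begin{proposition}\label{prop:schur}
If $\frac{2n}{n+1}<p\le2$, then
\[
\int_{\R^n}(Af)^p\,w^{p-2}\,d\xi\le C\int_\Omega f^p\,dx.
\]
\end{proposition}

\begin{proof}
Let $\theta=\frac1{n+1}$, and define $\e$ and $s$ by
\[
p(1-\e)=2-2\theta,\qquad s=2\theta-\e.
\]
Then $0<\e\le\theta$, so that $0<s<2\theta$, and
\begin{equation}\label{exponents}
\e(p-1)-s=p-2.
\end{equation}

\emph{Step 1: comparison of the weights.} Let $D(x,\xi)<3$, and put $K=S(\xi,3)$ and $K^*=S^*(x,3)$. Let $a_k^\pm$, $d_k$, $\ell_k$ and $W=W_K(x)$ be the quantities of Section~\ref{sec:main} for $x\in K$. For $\xi\in K^*$ we use the same quantities with the order of the coordinates reversed:
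\begin{gather*}
b_k^\pm:=\sup\{\pm(\xi_k'-\xi_k):\ \xi'\in K^*,\ \xi_j'=\xi_j\text{ for all }j<k\},\\
d_k^*:=\min\{b_k^+,b_k^-\},\quad\ell_k^*:=b_k^++b_k^-,\quad
W^*:=\prod_{k=1}^n(d_k^*)^{-(n-k)\theta}(\ell_k^*)^{-(k-1)\theta}.
\end{gather*}
The functions $a_k^\pm$ and $b_k^\pm$ of $(x,\xi)$ are lower semicontinuous on the open set $\{D<3\}$, so $W$ and $W^*$ are measurable.

Suppose that $x'\in K$ agrees with $x$ in the coordinates $j>k$, and that $\xi'\in K^*$ agrees with $\xi$ in the coordinates $j<k$. Then \eqref{four} gives
\[
(x_k'-x_k)(\xi_k'-\xi_k)=(x'-x)\cdot(\xi'-\xi)<6.
\]
Hence $a_k^+b_k^+\le6$ and $a_k^-b_k^-\le6$. It follows that $d_k\ell_k^*\le12$ and $\ell_kd_k^*\le12$, and therefore
\begin{equation}\label{WW}
WW^*=\prod_{k=1}^n(d_k\ell_k^*)^{-(k-1)\theta}(\ell_kd_k^*)^{-(n-k)\theta}\ge c.
\end{equation}

\emph{Step 2: three kernels.} On $\{D<3\}$ define, with $v=v(x)$ and $w=w(\xi)$,
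\[
H_1:=v^{-s}w^{\e}\,W,\qquad H_2:=w^{-s}v^{\e}\,W^*,\qquad H_3:=w^{-s}v^{1-s}.
\]
By \eqref{incl} and \eqref{incl*}, $v_K(x)\le6^nv$ and $v_{K^*}(\xi)\le6^nw$. By \eqref{dilate} and Lemma~\ref{lem:dual}, $|K|\le C/w$ and $|K^*|\le C/v$. Apply \eqref{weighted} to $K$, \eqref{weighted} in reversed coordinates to $K^*$, and \eqref{unweighted} to $K^*$. This gives, for all $\xi$ and $x$,
\begin{equation}\label{rows}
\int_{S(\xi,3)}H_1\,dx\le C,\qquad\int_{S^*(x,3)}(H_2+H_3)\,d\xi\le C.
\end{equation}
By \eqref{WW} and \eqref{exponents},
\[
(H_1H_2)^{p-1}H_3^{2-p}\ge c\,(vw)^{\e(p-1)-s}\,v^{2-p}=c\,w^{p-2}.
\]
The exponents $p-1$ and $2-p$ are nonnegative with sum $1$, so
\begin{equation}\label{split}
w^{p-2}H_1^{1-p}\le CH_2^{p-1}H_3^{2-p}\le C(H_2+H_3).
\end{equation}

\emph{Step 3: the Schur test.} H\"older's inequality and the first bound in \eqref{rows} give
\[
Af(\xi)^p\le\Big(\int_{S(\xi,3)}H_1\,dx\Big)^{p-1}\int_{S(\xi,3)}f^pH_1^{1-p}\,dx\le C\int_{S(\xi,3)}f^pH_1^{1-p}\,dx.
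\]
Multiply by $w^{p-2}$ and integrate in $\xi$. By \eqref{split} and the second bound in \eqref{rows},
\[
\int_{\R^n}(Af)^pw^{p-2}\,d\xi\le C\int_\Omega f^p\int_{S^*(x,3)}(H_2+H_3)\,d\xi\,dx\le C\int_\Omega f^p\,dx.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:one}]
We may assume $f\ge0$ and, by interpolation with $L^\infty$, that $p\le2$. Dividing $\phi$ by $2t$, we may also assume $t=\frac12$. By \eqref{dilate},
\[
\calM_{\phi,1/2}f(y)\le2^n\sup\{\av{f}{S(\xi_0,1)}:\ y\in S(\xi_0,1)\}.
\]
Let $y\in S(\xi_0,1)$ and $\xi\in R_{\phi^*}(\xi_0,1)$. By \eqref{incl*}, $S(\xi_0,1)\subset S(\xi,3)$, and in particular $\xi\in S^*(y,3)$. By Lemmas~\ref{lem:stable} and~\ref{lem:dual}, the numbers $w(\xi)$, $|R_{\phi^*}(\xi_0,1)|$ and $|S(\xi_0,1)|^{-1}$ are comparable. Hence $\av{f}{S(\xi_0,1)}\le Cw(\xi)Af(\xi)$. Raising this to the power $p$ and averaging over $\xi\in R_{\phi^*}(\xi_0,1)$, we obtain
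\[
\calM_{\phi,1/2}f(y)^p\le C\int_{S^*(y,3)}(Af)^p\,w^{p-1}\,d\xi.
\]
Now integrate in $y$ and use $|S(\xi,3)|\le C/w(\xi)$:
\[
\int_\Omega(\calM_{\phi,1/2}f)^p\,dy\le C\int_{\R^n}(Af)^p\,w^{p-2}\,d\xi.
\]
Proposition~\ref{prop:schur} completes the proof.
\end{proof}

\subsection{Covering and differentiation}

\begin{proof}[Proof of Corollary~\ref{cor:cover}]
(i) We follow the selection and duality argument of C\'ordoba--Fefferman \cite{CF}. Go through $\calF$ in any order, and keep a section if at least half of its measure lies outside the sections already kept. Let $S_1,\dots,S_m$ be the kept sections, $U'$ their union, and $E_k=S_k\setminus\bigcup_{j<k}S_j$. Then $\calM_\phi\chi_{U'}>\frac12$ on $U$, so $|U|\le C|U'|$ by Theorem~\ref{thm:all}. Let $p$ be the conjugate exponent of $q$. For $g\ge0$,
\[
\int g\sum_k\chi_{S_k}\le2\sum_k|E_k|\av{g}{S_k}\le2\int_{U'}\calM_\phi g\le C\|g\|_{L^p}|U'|^{1/q},
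\]
and the overlap bound follows by duality. If the heights lie in $[t,2t]$, use $\calM_{\phi,t}$ and Theorem~\ref{thm:one} in the last two steps.

(ii) We may assume $|U|<\infty$. Since $\calM_\phi\chi_{U\setminus E}\ge1-\delta$ on $U$, Theorem~\ref{thm:all}(i) gives $|U|-|E|\ge c(1-\delta)^n|U|$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:diff}]
By strict convexity, $S_\phi(y,t)$ shrinks to $y$ as $t\to0$. So the statement is local, and we may assume $f\in L^{n,1}(\Omega)$. For $g\in C_c(\Omega)$, the upper limit of the averages in question is at most $\calM_\phi(f-g)(y)+|f-g|(y)$. Since $C_c(\Omega)$ is dense in $L^{n,1}(\Omega)$, Theorem~\ref{thm:all}(i) shows that this upper limit vanishes almost everywhere.
\end{proof}

\section{Sharpness of the exponents}\label{sec:sharp}

We first construct a homogeneous convex function on a pyramid for which almost every point is joined to the apex by sections that are tubes of almost constant width. Let
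\[
\Gamma:=\{x:\ 0<x_n<\tfrac2n,\ 0<x_i<x_n\text{ for }i<n\},\qquad f_0(x):=\frac{\chi_\Gamma(x)}{x_n\log(e/x_n)}.
\]
Then $\Gamma\subset B_1(e_n)$, and $f_0\in L^n$ because $n\ge2$.

\begin{lemma}\label{lem:example}
There is a convex function $\psi$ on $\R^n$, positively homogeneous of degree one, with the following property. If $P$ is a bounded open convex set with $\Gamma\subset P\subset\{x_n>0\}$, then the sections of $\psi|_P$ satisfy
\[
\limsup_{t\to0}\av{f_0}{S_\psi(y,t)}=\infty\qquad\text{for a.e. }y\in\Gamma.
\]
\end{lemma}

\begin{proof}
Let $b_0,b_1,\dots$ be a sequence of odd integers $\ge3$ in which every such integer occurs infinitely often. Put $h_0=1$ and $h_{k+1}=h_k/b_k$. The intervals of generation $k$ are the intervals $(jh_k,(j+1)h_k)\subset(0,1)$ with $j$ an integer. Each such interval $J$ contains $b_k$ intervals of generation $k+1$, and we call the middle one $I(J)$. For every $k\ge0$ and every $J$ of generation $k$, place a mass $h_k^2$ at each endpoint of $I(J)$. Let $\nu$ be the sum of all these masses.

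An interval $J$ of generation $k$ receives no mass from earlier generations. From later generations it receives
\[
\sum_{j>k}2\,\frac{h_k}{h_j}\,h_j^2\le h_k^2.
\]
In particular $\nu$ is finite. Define
\[
\gamma(u):=\int(u-u')_+\,d\nu(u'),\qquad\psi(x):=\sum_{i<n}\int(x_i-u'x_n)_+\,d\nu(u').
\]
For $x_n>0$ we have $\psi(x)=x_n\sum_{i<n}\gamma(x_i/x_n)$.

Let $Y_k$ be the set of points of $(0,1)^{n-1}$ each of whose coordinates lies in $I(J)$ for some $J$ of generation $k$. These sets are independent, and $|Y_k|=b_k^{1-n}$. By the Borel--Cantelli lemma, almost every $y\in\Gamma$ has the following property: the numbers $u_i=y_i/y_n$ are not atoms of $\nu$, and for every odd $b\ge3$ there are infinitely many $k$ with $b_k=b$ and $(u_1,\dots,u_{n-1})\in Y_k$.

Fix such $y$, $b$ and $k$, with $b>n$. Write $h=h_k$, let $u_i\in I(J_i)$ with $J_i$ of generation $k$, and put $G_i(u)=\gamma(u)-\gamma(u_i)-\gamma'(u_i)(u-u_i)$. This is the integral of $|u-u'|\,d\nu(u')$ between $u_i$ and $u$. Hence
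\[
G_i(u)\ge h^2\operatorname{dist}(u,I(J_i))\ \text{ on }\R,\qquad G_i(u)\le2h^2|u-u_i|\ \text{ on }J_i.
\]
For $t=h^3/b$ consider
\[
S=S_\psi(y,t)=\Big\{x\in P:\ x_n\sum_{i<n}G_i(x_i/x_n)<t\Big\}.
\]
By the lower bound for $G_i$, the slice $S\cap\{x_n=r\}$ lies in a cube of side $(r+2)h/b$. So $|S|\le C_P(h/b)^{n-1}$, with $C_P$ depending only on $P$. Next let $1/b<r<2/n$. Since $\operatorname{dist}(I(J_i),\partial J_i)\ge h/3$, the upper bound for $G_i$ shows that the slice of $S\cap\Gamma$ at $x_n=r$ contains the cube $\{|x_i-ru_i|<h/(3nb),\ i<n\}$. Therefore
\[
\av{f_0}{S}\ge\frac c{C_P}\int_{1/b}^{2/n}\frac{dr}{r\log(e/r)}.
\]
Let $k\to\infty$ and then $b\to\infty$.
\end{proof}

We will use the following continuity property. Let $\Omega$ be bounded, let $\phi_j\to\phi$ uniformly, and suppose that all these convex functions are differentiable at $y$. Then $\nabla\phi_j(y)\to\nabla\phi(y)$, and so the indicator functions of $S_{\phi_j}(y,t)$ converge to that of $S_\phi(y,t)$ off the boundary of the latter set. Hence
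\begin{equation}\label{continuity}
\av{f}{S_{\phi_j}(y,t)}\to\av{f}{S_\phi(y,t)}\qquad\text{for }f\in L^1(\Omega),\ t>0.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:sharp}]
(i) Let $X$ be the complete metric space of convex functions in $C(\overline\Omega)$. For $\phi\in X$, $0\le f\in L^1(\Omega)$ and $k\ge1$, let $E_k(\phi,f)$ be the set of points $y$ of differentiability such that $\av{f}{S_\phi(y,t)}>k$ for some $t<1/k$. By \eqref{continuity} and Fatou's lemma, $\phi\mapsto|E_k(\phi,f)|$ is lower semicontinuous.

{\bf Claim.} There is a dimensional constant $c_0>0$ such that, for every $k$, every nonempty open subset of $X$ contains some $\phi$ with $|E_k(\phi,f)|>c_0$ for some $f\ge0$ with $\|f\|_{L^n}\le2^{-k}$.

The open set contains a maximum of finitely many distinct affine functions $L_j$. The convex sets $P_j=\{x\in\Omega:L_j>L_i\text{ for all }i\ne j\}$ cover $\Omega$ up to a null set, and we discard the indices for which $P_j$ is empty. For each $j$ there is an affine bijection $T_j$ with
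\[
\Gamma\subset T_jP_j\subset\{x_n>0\},\qquad|T_j^{-1}\Gamma|\ge c|P_j|.
\]
To see this, normalize $P_j$ so that $B_1\subset P_j\subset B_C$, and choose a boundary point and a supporting hyperplane there. Let $T_j^{-1}\Gamma$ be the pyramid with that apex over an $(n-1)$-dimensional cube of side $2/n$, centered at $0$ and parallel to the hyperplane.

Let $f$ be a positive multiple of $\sum_jf_0\circ T_j$ with $\|f\|_{L^n}\le2^{-k}$, and put
\[
\phi_\sigma:=\max_j\,(L_j+\sigma\,\psi\circ T_j).
\]
As $\sigma\to0^+$, the function $(\phi_\sigma-L_j)/\sigma$ eventually equals $\psi\circ T_j$ on each compact subset of $P_j$, and it tends to $+\infty$ on $P_i$ for $i\ne j$. So for a.e.\ $y\in P_j$ and every $t>0$, the set $S_{\phi_\sigma}(y,\sigma t)$ converges in measure to the section of $(\psi\circ T_j)|_{P_j}$ with center $y$ and height $t$. By Lemma~\ref{lem:example}, almost every $y\in\bigcup_jT_j^{-1}\Gamma$ belongs to $E_k(\phi_\sigma,f)$ for all small $\sigma$. The claim follows from Fatou's lemma.

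Let $X_k$ be the set of $\phi\in X$ such that $\phi(x)+\phi(x')>2\phi(\frac{x+x'}2)$ whenever $|x-x'|\ge1/k$. It is open and dense. By the claim and lower semicontinuity, we can choose nested closed balls $\mathcal B_k\subset X_k$ with positive radii tending to $0$, and functions $f_k\ge0$ with $\|f_k\|_{L^n}\le2^{-k}$, such that $|E_k(\cdot,f_k)|>c_0$ on $\mathcal B_k$. The common point $\phi$ of these balls is strictly convex. For $f=\sum_kf_k$, the conclusion holds on $\limsup_kE_k(\phi,f_k)$, a set of measure at least $c_0$.

(ii) Let $f(x)=|x|^{-(n+1)/2}/\log(4/|x|)$. It belongs to $L^{2n/(n+1)}(\Omega)$ because $2n/(n+1)>1$. Fix $y\in\Omega$ and write $x=ry/|y|+z$ with $z\perp y$. Then
\[
S_\phi(y,t)=\{x\in\Omega:\ |z|^2<2rt+t^2\},
\]
which has measure at most $Ct^{(n-1)/2}$ for $t<1$. Since $y_n>0$, the ball $\Omega$ contains the cone $\{|z|<\kappa r,\ 0<r<\kappa\}$ for some $\kappa\in(0,1)$ depending on $y$. So the section contains $\{|z|<\sqrt{rt},\ t/\kappa^2<r<\kappa\}$, and
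\[
\av{f}{S_\phi(y,t)}\ge c\int_{t/\kappa^2}^\kappa\frac{dr}{r\log(4/r)}\longrightarrow\infty\quad\text{as }t\to0.
\]

(iii) Let $u$ be either the function $\psi$ of Lemma~\ref{lem:example} or $|x|$. Choose $g_j\in C^\infty(\partial\Omega)$ with $|g_j-u|\le1/j$ on $\partial\Omega$. By Caffarelli--Nirenberg--Spruck \cite{CNS}, the Monge--Amp\`ere equation in a ball, with positive constant right hand side and smooth boundary values, has a convex solution that is smooth up to the boundary. Let $u_j$ be this solution for
\[
\det D^2u_j=j^{-n}\ \text{ in }\Omega,\qquad u_j=g_j\ \text{ on }\partial\Omega.
\]
Then
\[
u+\frac{|x-e_n|^2-1}{2j}-\frac1j\le u_j\le u+\frac1j\quad\text{in }\Omega.
\]
The left inequality is the comparison principle for Aleksandrov solutions \cite[Theorem~1.4.6]{G}. The right one holds because $u_j$ is convex and $u$ is linear on each chord of $\Omega$ issuing from the boundary point $0$. Thus $u_j\to u$ uniformly.

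The functions $\phi_j=ju_j$ satisfy $\det D^2\phi_j=1$ and $S_{\phi_j}(y,jt)=S_{u_j}(y,t)$. By \eqref{continuity} and Fatou's lemma, a weak type $(p,p)$ bound for the centered maximal functions of $\phi_j$, uniform in $j$, would pass to $u$. For $u=\psi$ and $p\le n$, this contradicts Lemma~\ref{lem:example} with $P=\Omega$. In the same way, a bound at fixed height, uniform in $j$ and in the height, would pass to $u=|x|$. For $p\le2n/(n+1)$ this contradicts (ii).
\end{proof}

\begin{remark}\label{rem:MA}
If averages and norms are taken with respect to the Monge--Amp\`ere measure $\mu$ of $\phi$, there is no uniform maximal inequality for any $p<\infty$. Take $\phi(x)=\max\{|x|,\,\lambda|x|-\lambda+1\}$ on $B_2$, with $\lambda>1$. Then $\mu$ consists of a mass $|B_1|$ at the origin and a mass $(\lambda^n-1)|B_1|$ spread uniformly over the unit sphere. For $|y|=1$, the section $\{\phi(x)<x\cdot y+t\}$ contains $0$ and $y$, and its $\mu$-measure tends to $|B_1|$ as $t\to0$. So the maximal function of $\chi_{\{0\}}$ equals $1$ $\mu$-almost everywhere, and the operator has norm at least $\lambda^{n/p}$ on $L^p(\mu)$.
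\end{remark}

\begin{thebibliography}{AAFM}

\bibitem[AFT]{AFT} H. Aimar, L. Forzani and R. Toledano, \emph{Balls and quasi-metrics: a space of homogeneous type modeling the real analysis related to the Monge--Amp\`ere equation}, J. Fourier Anal. Appl. 4 (1998), 377--381.

\bibitem[AAFM]{AAFM} R. Arya, S. Arya, G. D. da Fonseca and D. M. Mount, \emph{Optimal bound on the combinatorial complexity of approximating polytopes}, arXiv:1910.14459.

\bibitem[BL]{BL} I. B\'ar\'any and D. G. Larman, \emph{Convex bodies, economic cap coverings, random polytopes}, Mathematika 35 (1988), 274--291.

\bibitem[B]{B} J. Bourgain, \emph{Estimations de certaines fonctions maximales}, C. R. Acad. Sci. Paris S\'er. I Math. 301 (1985), 499--502.

\bibitem[BI]{BI} E. M. Bronshtein and L. D. Ivanov, \emph{The approximation of convex sets by polyhedra}, Siberian Math. J. 16 (1975), 852--853.

\bibitem[C1]{C1} L. A. Caffarelli, \emph{Interior $W^{2,p}$ estimates for solutions of the Monge--Amp\`ere equation}, Ann. of Math. 131 (1990), 135--150.

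\bibitem[C2]{C2} L. A. Caffarelli, \emph{Boundary regularity of maps with convex potentials}, Comm. Pure Appl. Math. 45 (1992), 1141--1151.

\bibitem[CG1]{CG1} L. A. Caffarelli and C. E. Guti\'errez, \emph{Real analysis related to the Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. 348 (1996), 1075--1092.

\bibitem[CG2]{CG2} L. A. Caffarelli and C. E. Guti\'errez, \emph{Properties of the solutions of the linearized Monge--Amp\`ere equation}, Amer. J. Math. 119 (1997), 423--465.

\bibitem[CNS]{CNS} L. A. Caffarelli, L. Nirenberg and J. Spruck, \emph{The Dirichlet problem for nonlinear second-order elliptic equations I. Monge--Amp\`ere equation}, Comm. Pure Appl. Math. 37 (1984), 369--402.

\bibitem[CF]{CF} A. C\'ordoba and R. Fefferman, \emph{A geometric proof of the strong maximal theorem}, Ann. of Math. 102 (1975), 95--100.

\bibitem[DF]{DF} G. De Philippis and A. Figalli, \emph{$W^{2,1}$ regularity for solutions of the Monge--Amp\`ere equation}, Invent. Math. 192 (2013), 55--69.

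\bibitem[D]{D} R. M. Dudley, \emph{Metric entropy of some classes of sets with differentiable boundaries}, J. Approx. Theory 10 (1974), 227--236.

\bibitem[ELR]{ELR} G. Ewald, D. G. Larman and C. A. Rogers, \emph{The directions of the line segments and of the $r$-dimensional balls on the boundary of a convex body in Euclidean space}, Mathematika 17 (1970), 1--20.

\bibitem[FM]{FM} L. Forzani and D. Maldonado, \emph{On geometric characterizations for Monge--Amp\`ere doubling measures}, J. Math. Anal. Appl. 275 (2002), 721--732.

\bibitem[G]{G} C. E. Guti\'errez, \emph{The Monge--Amp\`ere Equation}, Birkh\"auser, Boston, 2001.

\bibitem[GH]{GH} C. E. Guti\'errez and Q. Huang, \emph{Geometric properties of the sections of solutions to the Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. 352 (2000), 4381--4396.

\bibitem[GN]{GN} C. E. Guti\'errez and T. Nguyen, \emph{Interior second derivative estimates for solutions to the linearized Monge--Amp\`ere equation}, Trans. Amer. Math. Soc. 367 (2015), 4537--4568.

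\bibitem[HS]{HS} P. Hagelstein and A. Stokolos, \emph{Tauberian conditions for geometric maximal operators}, Trans. Amer. Math. Soc. 361 (2009), 3031--3040.

\bibitem[K]{K} H. Knothe, \emph{Contributions to the theory of convex bodies}, Michigan Math. J. 4 (1957), 39--52.

\bibitem[LN1]{LN1} N. Q. Le and T. Nguyen, \emph{Geometric properties of boundary sections of solutions to the Monge--Amp\`ere equation and applications}, J. Funct. Anal. 264 (2013), 337--361; arXiv:1205.6882.

\bibitem[LN2]{LN2} N. Q. Le and T. Nguyen, \emph{Global $W^{2,p}$ estimates for solutions to the linearized Monge--Amp\`ere equations}, Math. Ann. 358 (2014), 629--700.

\bibitem[M]{M} A. M. Macbeath, \emph{A theorem on non-homogeneous lattices}, Ann. of Math. 56 (1952), 269--293.

\bibitem[S]{S} O. Savin, \emph{Pointwise $C^{2,\alpha}$ estimates at the boundary for the Monge--Amp\`ere equation}, J. Amer. Math. Soc. 26 (2013), 63--99.

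\end{thebibliography}
\end{document}
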